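\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbD}{{\mathbb{D}}}
\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbZ}{{\mathbb{Z}}}
\newcommand{\fre}{{\mathfrak{e}}}
\newcommand{\ol}{\overline}
\newcommand{\ti}{\tilde}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\title[Limit Points of Toda and Schur Flows]{Long Time Limit Points of Toda and
Schur Flows with Arbitrary Bounded Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

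\begin{document}

\begin{abstract}
We study the limit points, in space and time, of an arbitrary bounded solution of the
Toda lattice on $\bbZ$. Each limit point comes with a cut of the spectral line. Above
the cut, its spectrum lies in the essential spectrum of the right half of the initial
Jacobi matrix, and it is reflectionless on the absolutely continuous spectrum of that
half. Below the cut, the same holds for the left half. For the Schur flow, the circle
is cut into two arcs. In particular, limit points are reflectionless on the absolutely
continuous spectrum of multiplicity two. We prove this for the whole Toda hierarchy
and for KdV, which answers a question of Remling. Applications include soliton
resolution and finite gap asymptotics for steplike data, with no rate of decay, and
asymptotics for the semi-infinite Schur flow that are uniform in $n$.
\end{abstract}

\maketitle

\section{Introduction} \label{s1}

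This paper concerns the behavior as $t\to\infty$ of the Toda lattice
\begin{equation} \label{1.1}
\dot a_n=a_n(b_{n+1}-b_n), \qquad \dot b_n=2(a_n^2-a_{n-1}^2)
\end{equation}
with bounded $a_n>0$ and $b_n\in\bbR$, and of the Schur flow
\begin{equation} \label{1.2}
\dot\alpha_n=(1-\abs{\alpha_n}^2)(\alpha_{n+1}-\alpha_{n-1})
\end{equation}
with $\alpha_n$ in the unit disk $\bbD$. Here $n\in\bbZ$. For \eqref{1.2} we also allow
the half-line $n\geq 0$ with $\alpha_{-1}=-1$. In the variables $i^{-n}\alpha_n$,
\eqref{1.2} is the defocusing Ablowitz--Ladik equation.

Our starting point is the paper \cite{Sim07} of Simon. Following work of Moser
\cite{Mo}, Deift--Li--Tomei \cite{DLT}, and Golinskii \cite{Gol}, he found
$\lim_{t\to\infty}\alpha_n(t)$ on the half-line, at fixed $n$, for every real initial
condition. The answer is read off from the spectrum. He singled out $n$ proportional to
$t$ as the difficult regime. In that regime, and on $\bbZ$, the usual tool is inverse
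scattering, which needs data that approach a constant or finite gap background at a
definite rate. We will prove a theorem that, like Simon's, applies to all initial data,
and that holds on $\bbZ$ and in every regime of $n$ and $t$.

Let $J$ be the Jacobi matrix $(Ju)_n=a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1}$. A {\it limit
point\/} of a solution $J(t)$ is a Jacobi matrix $\ti J$ with
\begin{equation} \label{1.3}
\begin{gathered}
\ti a_j=\lim_{k\to\infty}a_{n_k+j}(t_k), \qquad \ti b_j=\lim_{k\to\infty}b_{n_k+j}(t_k),\\
t_k\geq 0, \qquad t_k+\abs{n_k}\to\infty .
\end{gathered}
\end{equation}
Since $\|J(t)\|$ is constant, every such sequence $(n_k,t_k)$ has a subsequence along
which the limits exist. Some $\ti a_j$ may vanish, and then $\ti J$ is a direct sum of
blocks. We write $\ti J^\circ$ for the block containing the site $0$. The other blocks
are reached by shifting $n_k$.

Let $J_+$ and $J_-$ be the restrictions of $J$ to $n\geq0$ and $n<0$, and put
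\begin{equation} \label{1.4}
M_+(z)=\frac{1}{\langle\delta_0,(z-J_+)^{-1}\delta_0\rangle}, \quad
M_-(z)=a_{-1}^2\langle\delta_{-1},(z-J_-)^{-1}\delta_{-1}\rangle .
\end{equation}
$J$ is {\it reflectionless\/} on $S\subset\bbR$ if $M_+(x+i0)=\ol{M_-(x+i0)}$ for a.e.\
$x\in S$. We write $E_\pm$ for the essential spectra of $J_\pm(0)$ and $\Sigma_\pm$ for
the essential supports of their absolutely continuous spectra. Our main result is:

\begin{theorem} \label{T1.1}
Let $\ti J$ be a limit point of a bounded solution of \eqref{1.1}. There is
$\lambda\in[-\infty,\infty]$ such that, with $I_-=(-\infty,\lambda)$ and
$I_+=(\lambda,\infty)$,
\begin{enumerate}
\item[{\rm(i)}] $\ti J$ is reflectionless on $(\Sigma_+\cap I_+)\cup(\Sigma_-\cap I_-)$;
\item[{\rm(ii)}] $\spec(\ti J^\circ)\cap I_\pm\subset E_\pm$.
\end{enumerate}
For the flow \eqref{5.1} of the Toda hierarchy given by a polynomial of degree $d$,
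{\rm(i)} and {\rm(ii)} hold with disjoint open sets $I_\pm$ whose union omits at most
$d$ real points.
\end{theorem}

For the Schur flow, let $f_+(z)/z$ be the Schur function with parameters
$\alpha_0,\alpha_1,\dots$ and let $f_-(z)$ be the one with parameters
$-\bar\alpha_{-1},-\bar\alpha_{-2},\dots$. As usual \cite{OPUC}, a list of parameters
ends at its first unimodular entry. The sequence $\alpha$ is {\it reflectionless\/} on
$S\subset\partial\bbD$ if $f_+=\bar f_-$ a.e.\ on $S$. Call a point of $\partial\bbD$
{\it regular\/} for $f_\pm$ if $f_\pm$ continues analytically to a neighborhood of it
and has modulus one on the circle there. Let $\spec(\alpha)$ be the complement of the
set of points that are regular for both functions and have $f_+f_-\neq1$. This is the
spectrum of the block of the extended CMV matrix containing the site $0$; see
\cite{GZ}. For the initial data, let $E_\pm$ be the set of points that are not regular
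for $f_\pm$, and let $\Sigma_\pm=\{\abs{f_\pm}<1\}\subset\partial\bbD$. These sets have
the same spectral meaning as before. On the half-line, $E_-=\Sigma_-=\emptyset$. Limit
points are defined as in \eqref{1.3}.

\begin{theorem} \label{T1.2}
Let $\ti\alpha$ be a limit point of a solution of \eqref{1.2}. There are disjoint open
arcs $I_\pm$ {\rm(}possibly empty or all of $\partial\bbD${\rm)}, whose union omits at
most two points, such that
\begin{enumerate}
\item[{\rm(i)}] $\ti\alpha$ is reflectionless on $(\Sigma_+\cap I_+)\cup(\Sigma_-\cap I_-)$;
\item[{\rm(ii)}] $\spec(\ti\alpha)\cap I_\pm\subset E_\pm$.
\end{enumerate}
\end{theorem}

When $t_k=0$ and $n_k\to+\infty$, $I_+$ is the whole line or circle. Then (i) is the
theorem of Remling \cite{Rem11}, which builds on Breimesser--Pearson \cite{BP}, and its
CMV version is due to Breuer--Ryckman--Zinchenko \cite{BRZ}. In \cite{Rem15}, Remling
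showed that the absolutely continuous spectrum of multiplicity two,
$\Sigma_+\cap\Sigma_-$, survives in limits along Toda and KdV flows, and he raised the
question of whether these limits are reflectionless there. Kotani \cite{Kot} had proved
a result of this kind for KdV with a special class of initial data. The answer is yes.

\begin{theorem} \label{T1.3}
Every limit point is reflectionless on $\Sigma_+\cap\Sigma_-$ for bounded solutions of
any flow of the Toda hierarchy, for solutions of the Schur flow, and for smooth real
solutions of $q_t=6qq_x-q_{xxx}$ with $q,q_x,q_{xx}$ bounded on $\bbR\times[0,\infty)$.
\end{theorem}

For KdV, the spectral notions refer to $-d^2/dx^2+q$, and limit points are locally
uniform limits of $q(x_k+\cdot\,,t_k)$ with $t_k+\abs{x_k}\to\infty$.

Parts (i) and (ii) together are strongest when $\Sigma_\pm=E_\pm$ up to null sets. We
give three applications. A {\it finite gap set\/} is a finite union of nondegenerate
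compact intervals.

\begin{theorem} \label{T1.4}
For \eqref{1.1}, suppose $E_\pm$ are finite gap sets and $\Sigma_\pm=E_\pm$. For each
$q\in\bbR$, there is a finite gap set $\fre(q)$, possibly empty, that depends only on
$q$ and $E_\pm$ and has the following property. If $t_k\to\infty$ and $n_k/t_k\to q$,
then $\ti J$ is reflectionless on $\fre(q)$, and $\spec(\ti J^\circ)$ consists of
$\fre(q)$ and at most one more point. If $\fre(q)\neq\emptyset$, then
$\ti J^\circ=\ti J$.
\end{theorem}

So along each ray with $\fre(q)\neq\emptyset$ one sees a finite gap solution carrying
at most one soliton. On a constant background we can also locate the solitons.

\begin{theorem} \label{T1.5}
For \eqref{1.1}, suppose $E_\pm=\Sigma_\pm=[-2,2]$. Let
$\lambda_j=\zeta_j+\zeta_j^{-1}$, $\abs{\zeta_j}>1$, be the eigenvalues of $J(0)$
outside $[-2,2]$; there may be infinitely many. Let $N_j(t)$ be a site at which the
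corresponding eigenvector of $J(t)$ has largest modulus. Then
\begin{equation} \label{1.5}
\lim_{t\to\infty}\frac{N_j(t)}{t}=-\frac{\zeta_j-\zeta_j^{-1}}{\log\abs{\zeta_j}} .
\end{equation}
If $n_k-N_j(t_k)$ is bounded, then $\ti J$ is a single soliton, that is, it is
reflectionless on $[-2,2]$ and has spectrum $[-2,2]\cup\{\lambda_j\}$. If
$\abs{n_k-N_j(t_k)}\to\infty$ for every $j$, then $\ti a_n\equiv1$ and $\ti b_n\equiv0$.
\end{theorem}

The last application gives the leading term in the regime singled out in \cite{Sim07}.

\begin{theorem} \label{T1.6}
{\rm(a)} For \eqref{1.2} on $\bbZ$, if $\Sigma_\pm=\partial\bbD$, then
$\sup_n\abs{\alpha_n(t)}\to0$.

{\rm(b)} On the half-line, suppose the measure with Verblunsky coefficients
$\alpha_n(0)$ has an a.e.\ positive density. Then, uniformly in $n\geq0$,
\begin{equation} \label{1.6}
\abs{\alpha_n(t)}^2-\Bigl(1-\frac{n}{2t}\Bigr)_+\to0, \qquad
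\alpha_n(t)+\alpha_{n-1}(t)\to0 .
\end{equation}
For real data, $\alpha_n(t)-(-1)^n(1-n/2t)_+^{1/2}\to0$ uniformly in $n$.
\end{theorem}

\begin{remarks}
1. The hypotheses of Theorems~\ref{T1.5} and \ref{T1.6} hold for all square summable
perturbations of the free case, by Killip--Simon \cite{KS} and by Szeg\H{o}'s theorem.

\smallskip
2. For data that converge rapidly to their backgrounds, these pictures are known in much
more detail. See \cite{Kam,KrT} for a constant background, \cite{KaT} for a periodic
one, \cite{VDO,DKKZ,EMT} for the shock and rarefaction problems, and \cite{CFH} for the
Ablowitz--Ladik equation. The case $\alpha_n(0)\equiv0$ of \eqref{1.6} is contained in
Baik--Deift--Johansson \cite{BDJ}. For related results on varying weights, see
\cite{Tot,BCL}. Our method gives neither rates nor phases.
\end{remarks}

The proof of Remling's theorem uses the fact that spatial transfer matrices preserve a
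half-plane when the spectral parameter is complex. Transfer matrices in time do not. We
will recover enough of this property locally. The growth rate $\Gamma$ of a Weyl
solution between $(0,0)$ and $(n_k,t_k)$ is harmonic off the real axis, and
$\abs{\Gamma}$ is subharmonic across it. This forces $\Gamma$ to have a fixed sign near
all but a few real points, and the sign defines $I_\pm$. The main technical step,
Lemma~\ref{L3.2}, turns the sign of the limit $\Gamma$ into a bound that holds before
the limit, uniformly in $k$ and down to the real axis.

Section~\ref{s2} sets up notation and reproves Remling's theorem in a form we can
localize. Section~\ref{s3} contains the potential theory, and Section~\ref{s4} a general
theorem on sequences of transfer matrices. We apply it to Toda and KdV flows in
Section~\ref{s5} and to the Schur flow in Section~\ref{s6}. Theorems~\ref{T1.4} and
\ref{T1.5} are proved in Section~\ref{s7}, and Theorem~\ref{T1.6} in Section~\ref{s8}.
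An appendix proves the case of Levinson's theorem that we use.

\section{A Theorem of Remling} \label{s2}

Write $z=x+iy$ and $\bbC_+=\{y>0\}$. A {\it pair\/} $f=(f_+,f_-)$ consists of two
analytic maps $\bbC_+\to\ol\bbD$ whose product is not a constant of modulus one. Put
$D_f=1-f_+f_-$. By the Schwarz--Pick lemma,
\begin{equation} \label{2.1}
\abs{D_f(z)}\geq cy
\end{equation}
on bounded subsets of $\bbC_+$, where $c>0$ depends only on the set and on an upper
bound, less than one, for $\abs{f_+f_-(i)}$. We define regular points, $\spec(f)$, and
the reflectionless property as before Theorem~\ref{T1.2}, with $\bbR$ in place of
$\partial\bbD$. Let $E(f_\pm)$ be the set of real points not regular for $f_\pm$, and
let $\Sigma(f_\pm)=\{x\mid\abs{f_\pm(x)}<1\}$.

A {\it transfer matrix\/} is an entire function $T\colon\bbC\to SL(2,\bbC)$ with
$T(x)\in SU(1,1)$ for real $x$. By reflection,
\begin{equation} \label{2.2}
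T(\bar z)=\Pi\,\ol{T(z)}\,\Pi, \qquad \Pi=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\end{equation}
We say $T$ {\it carries\/} the pair $f$ to the pair $g$ if, on $\bbC_+$,
\begin{equation} \label{2.3}
T\binom{1}{f_+}=\psi\binom{1}{g_+}, \qquad T\binom{f_-}{1}=\chi\binom{g_-}{1}
\end{equation}
with scalar functions $\psi,\chi$. These are analytic and have no zeros.

In this section and in Section~\ref{s4}, $T_k$ carries a fixed pair $f$ to pairs $g_k$,
and $g_k$ converges locally uniformly to a pair $g$. For $w\in\bbD$, define a
meromorphic function $H_k=H_k(\,\cdot\,;w)$ by
\begin{equation} \label{2.4}
T_k\binom{w}{1}\ \text{ is a multiple of }\ \binom{H_k}{1}.
\end{equation}
We will use the standard fact that if uniformly bounded harmonic functions on a
half-disk converge pointwise, then their boundary values converge weak-$*$ on the
diameter.

\begin{proposition} \label{P2.1}
Let $\Omega$ be a disk centered on $\bbR$. Suppose that for each $w\in\bbD$, the $H_k$
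are uniformly bounded on $\Omega\cap\bbC_+$ for large $k$ and converge there to $g_-$.
Then $g$ is reflectionless on $\Sigma(f_+)\cap\Omega$.
\end{proposition}

\begin{proof}
For a.e.\ real $x$, $T_k(x)$ acts as an automorphism of $\bbD$ that takes $w$ to
$H_k(x)$ and $\ol{f_+(x)}$ to $\ol{g_{k,+}(x)}$. It preserves pseudohyperbolic distance,
so
\[
\bigl|H_k(x)-\ol{g_{k,+}(x)}\bigr|\leq
2\,\biggl|\frac{w-\ol{f_+(x)}}{1-wf_+(x)}\biggr| .
\]
This bound passes to weak-$*$ limits, so it holds for $\abs{g_--\bar g_+}$ a.e.\ on
$\Omega\cap\bbR$. Take the infimum over a countable dense set of $w$. It is zero when
$\abs{f_+(x)}<1$.
\end{proof}

If $T_k$ is a product of $n_k\to\infty$ Szeg\H{o} matrices (see \eqref{6.1}), then $H_k$
is a Schur function with the same first $n_k$ parameters as $g_{k,-}$. The hypothesis is
then clear, and we obtain the CMV form of Remling's theorem. The use of M\"obius
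invariance is the idea of Breimesser--Pearson \cite{BP}. We have only replaced their
value distributions by weak-$*$ limits.

\section{A Minimum Principle} \label{s3}

We need the following case of Levinson's $\log\log$ theorem, proved in the appendix.

\begin{lemma} \label{L3.1}
Let $\Omega\subset\bbC$ be open and $C>0$. The subharmonic functions $v$ on $\Omega$
with $v(z)\leq\exp(C\abs{y}^{-1/2})$ for $y\neq0$ are uniformly bounded above on each
compact subset of $\Omega$.
\end{lemma}

Let $Q=\{\abs{x}<1,\abs{y}<1\}$ and $Q_+=Q\cap\bbC_+$. Harmonic functions on subsets of
$\bbC_+$ are always extended to $y<0$ so as to be even in $y$. The point of the next
lemma is that $K$ does not depend on $\tau$.

\begin{lemma} \label{L3.2}
For $C_0>0$ and $0<y_0\leq\frac18$, there is $K$ with the following property. Let
$\Gamma$ be harmonic on $Q_+$, let $v$ be subharmonic on $Q$, and suppose
\begin{equation} \label{3.1}
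\abs{\Gamma}\leq v\leq\abs{\Gamma}+C_0\log(e/\abs{y}) \qquad (y\neq0).
\end{equation}
Suppose also that, for some $\tau>0$,
\begin{equation} \label{3.2}
\Gamma\geq-\tau \text{ on } Q_+, \qquad
\Gamma(x+iy_0)\geq64\tau y_0^2 \text{ for } \abs{x}\leq\tfrac34 .
\end{equation}
Then
\begin{equation} \label{3.3}
\Gamma(x+iy)\geq-\bigl(K+\log(1/y)\bigr)^3 \qquad
(\abs{x}\leq\tfrac14,\ 0<y\leq y_0).
\end{equation}
\end{lemma}

\begin{remark}
The quadratic barrier below is borrowed from the theory of the thin obstacle problem;
see Athanasopoulos--Caffarelli--Salsa \cite{ACS}. The logarithmic term and the
rescaling are there to handle the error in \eqref{3.1}.
\end{remark}

\begin{proof}
Suppose there are counterexamples for a sequence $K\to\infty$. All limits below are
along this sequence. Put $\Lambda(y)=(K+\log(1/y))^3$. Let \eqref{3.3} fail at a point
with real part $x_0$, and consider
\[
\Phi=\Gamma+\Lambda(y)+32\tau\bigl((x-x_0)^2-2y^2\bigr)
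\]
for $\abs{x-x_0}\leq\frac12$, $0<y\leq y_0$. Then $\Phi$ takes a negative value. By
\eqref{3.2}, $\Phi>0$ if $y=y_0$ or $\abs{x-x_0}\geq\frac14$, and
$\Phi\geq\Lambda(y)-2\tau$ everywhere. So $\Phi$ has a negative minimum at an interior
point $z_*=x_*+iy_*$ with $\abs{x_*-x_0}<\frac14$. Put
\begin{gather*}
\ell=K+\log(1/y_*), \qquad s=3\ell^2, \qquad m=-\Gamma(z_*), \\
\theta=32\tau y_*^2/s, \qquad p=64\tau(x_*-x_0)y_* .
\end{gather*}

We first compare these quantities. We have $\ell^3<2\tau$. The inequality
$\Delta\Phi(z_*)\geq0$ reads $64\tau y_*^2\leq3\ell^2+6\ell$. Hence $\theta\leq1$ and
$y_*^2\leq1/\ell$. For $\ell\geq12$, $\Phi(z_*)<0$ gives
$m\geq\frac12\ell^3+32\tau(x_*-x_0)^2$, and so $p^2\leq4ms$. Therefore
\begin{equation} \label{3.4}
y_*\to0, \qquad s/m\to0, \qquad p/m\to0 .
\end{equation}

Now let $\zeta=\xi+i\eta$, and define
\[
h(\zeta)=\frac{\Gamma(x_*+y_*\zeta)+m+p\xi}{s}, \qquad
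u(\zeta)=\frac{v(x_*+y_*\zeta)-m-p\xi}{s} .
\]
Then $h$ is harmonic for $\eta>0$, $u$ is subharmonic, $h(i)=0$, and $u(i)\geq0$. Since
$z_*$ minimizes $\Phi$,
\begin{equation} \label{3.5}
h(\zeta)\geq\frac{\ell^3-(\ell-\log\eta)^3}{3\ell^2}-\theta(\xi^2-2\eta^2+2)
\end{equation}
on rectangles that exhaust $\bbC_+$. The first term on the right tends to $\log\eta$ and
is at least $-(1+\abs{\log\eta})^3$. Thus, for $0<\eta_0\leq1$, the function
$h+C(1+\abs{\log\eta_0})^3$ is positive on a half-disk of fixed large radius with base
on $\eta=\eta_0/2$. Harnack's inequality there gives $\abs{h}\leq C\eta^{-2}$ on bounded
sets. After passing to a subsequence, $\theta\to\theta_\infty\geq0$, $h\to h_\infty$
locally uniformly off the real axis, and
\begin{equation} \label{3.6}
-h_\infty(\zeta)\leq-\log\abs{\eta}+\theta_\infty(\xi^2-2\eta^2+2) .
\end{equation}

We have $\Gamma(x_*+y_*\zeta)=sh(\zeta)-(m+p\xi)$, and $m+p\xi>0$ eventually on bounded
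sets. After division by $s$, the error term in \eqref{3.1} is at most
$C_0(\ell+\abs{\log\abs{\eta}})/s$. So $u\leq C\eta^{-2}$ on bounded sets, and by
Lemma~\ref{L3.1} the functions $u$ are locally uniformly bounded above. At a fixed
nonreal $\zeta$, \eqref{3.4} shows that $\Gamma(x_*+y_*\zeta)$ is eventually negative.
Hence $u(\zeta)\to-h_\infty(\zeta)$.

Apply the submean inequality to $u$ on the circle $\abs{\zeta-i}=4$. The averages of
$\log\abs{\eta}$ and of $\xi^2-2\eta^2+2$ over this circle are $\log2$ and $-8$. By
Fatou's lemma and \eqref{3.6},
\[
0\leq\limsup u(i)\leq-\log2-8\theta_\infty ,
\]
which is impossible.
\end{proof}

For $\Gamma$ harmonic on $\bbC_+$, define disjoint open sets
\begin{equation} \label{3.7}
I_\pm=\{x\in\bbR\mid\pm\Gamma(z)>0 \text{ for all } z\in\bbC_+ \text{ near } x\}.
\end{equation}

\begin{proposition} \label{P3.3}
Let $\Gamma\not\equiv0$ be harmonic on $\bbC_+$. Suppose there is a subharmonic function
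$V$ on $\bbC$ that equals $\abs{\Gamma}$ off $\bbR$. Then
\begin{enumerate}
\item[{\rm(i)}] $I_+\cup I_-$ contains almost every real $x$, and every real $x$ with
$V(x)>0$;
\item[{\rm(ii)}] every component of $\{z\in\bbC_+\mid\Gamma(z)\neq0\}$ is unbounded.
\end{enumerate}
\end{proposition}

\begin{proof}
We may suppose $\Gamma$ is not constant. Note that $V\geq0$ everywhere.

(i) We claim $x_0\in I_+\cup I_-$ if there are $r_j\downarrow0$ and real $c_j$ such that
the functions $\Gamma_j(\zeta)=c_j\Gamma(x_0+r_j\zeta)$ are bounded by a constant $C$ on
$Q_+$ and converge locally uniformly on $\bbC_+$ to $1$ or to $\eta$. Indeed, choose
$y_0\leq\frac18$ with $128Cy_0\leq1$. For a fixed large $j$ and every $N>0$,
Lemma~\ref{L3.2} applies to $N\Gamma_j$ with $\tau=NC$ and $C_0=1$. Letting
$N\to\infty$ in \eqref{3.3}, we get $\Gamma_j\geq0$ near $0$. The minimum principle
makes the inequality strict, which proves the claim.

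Suppose $V(x_0)>0$. By upper semicontinuity and the submean inequality,
$V(x_0+r\zeta)\to V(x_0)$ in $L^1_{\rm loc}$ as $r\downarrow0$. So a subsequence of the
bounded harmonic functions $\Gamma(x_0+r\zeta)$ tends to one of the constants
$\pm V(x_0)$, and the claim applies.

Now consider $Z=\{x\in\bbR\mid V(x)=0\}$. For a.e.\ $x$, the Riesz measure of $V$ gives
mass $O(r)$ to the disk of radius $r$ about $x$. (Project the measure locally to $\bbR$
and differentiate.) If such an $x$ lies in $Z$, Jensen's formula shows that the mean of
$V$ over the circle of radius $r$ is $O(r)$. Since $V\geq0$, it follows that
$V(z)=O(\abs{z-x})$. Thus, up to a null set, $Z$ is the union of the closed sets
\[
Z_M=\{x\in\bbR\mid V(z)\leq M\abs{z-x} \text{ whenever } \abs{z-x}<1\}.
\]
The analytic function $\partial\Gamma/\partial z\not\equiv0$ is nontangentially bounded
at each point of $Z_M$. By the theorems of Privalov \cite[Ch.~XIV, \S1]{Zyg}, it has a
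finite nonzero nontangential limit at a.e.\ $x_0\in Z_M$. At such a point,
\[
r^{-1}\Gamma(x_0+r\zeta)\to c\xi+c'\eta, \qquad (c,c')\neq(0,0),
\]
and the left side is bounded by $M\abs{\zeta}$. If $x_0$ is also a density point of
$Z_M$, then every real $\xi$ is a limit of points of $r^{-1}(Z_M-x_0)$. This gives
$\abs{c\xi+c'\eta}\leq M\eta$, so $c=0$, and the claim applies again.

(ii) Let $U$ be a bounded component and $S=\sup_U\abs{\Gamma}$. By the maximum
principle, $S$ is approached along a sequence in $U$ that tends to a real point $x_0$.
Then $V(x_0)\geq S>0$. By (i), $U$ contains all points of $\bbC_+$ near $x_0$. So
$V\leq S$ near $x_0$, and $V$ has a local maximum at $x_0$. Hence $\Gamma$ is constant,
a contradiction.
\end{proof}

\section{Limits Along Growing Transfer Matrices} \label{s4}

We return to the setting of Section~\ref{s2}. With $\psi_k$ as in \eqref{2.3}, put
\[
\Gamma_k=-\log\abs{\psi_k}, \qquad v_k=\log(\sqrt2\,\|T_k\|).
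\]
$\Gamma_k$ is harmonic on $\bbC_+$. The function $v_k$ is subharmonic on $\bbC$, as in
Craig--Simon \cite{CS}, and it is even in $y$ by \eqref{2.2}. We claim that, on bounded
sets and uniformly in $k$,
\begin{equation} \label{4.1}
\abs{\Gamma_k}\leq v_k\leq\abs{\Gamma_k}+\log(1/\abs{y})+C .
\end{equation}
The first inequality follows from \eqref{2.3} and $\|T_k^{-1}\|=\|T_k\|$. For the
second, \eqref{2.3} says
\[
T_k=\begin{pmatrix}1&g_{k,-}\\g_{k,+}&1\end{pmatrix}
\begin{pmatrix}\psi_k&0\\0&\chi_k\end{pmatrix}
\begin{pmatrix}1&f_-\\f_+&1\end{pmatrix}^{-1}, \qquad \psi_k\chi_kD_{g_k}=D_f .
\]
So $\|T_k\|\leq4e^{\abs{\Gamma_k}}/\min(\abs{D_f},\abs{D_{g_k}})$, and we apply
\eqref{2.1}.

\begin{theorem} \label{T4.1}
Let $\tau_k\to\infty$. Suppose $\log\|T_k\|=O(\tau_k)$ uniformly on compact subsets of
$\bbC$, and $\Gamma_k/\tau_k\to\Gamma\not\equiv0$ on $\bbC_+$. Then
Proposition~\ref{P3.3} applies to $\Gamma$, and for each choice of sign,
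\begin{enumerate}
\item[{\rm(i)}] $g$ is reflectionless on $\Sigma(f_\pm)\cap I_\pm$;
\item[{\rm(ii)}] $\spec(g)\cap I_\pm\subset E(f_\pm)$;
\item[{\rm(iii)}] the even extension of $\Gamma$ is harmonic across
$I_\pm\setminus E(f_\pm)$;
\item[{\rm(iv)}] $\pm\Gamma(x+i0)\leq0$ for a.e.\ $x\in\Sigma(f_\pm)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{4.1} and bounded convergence, $v_k/\tau_k\to\abs{\Gamma}$ in
$L^1_{\rm loc}(\bbC)$. So $\abs{\Gamma}$ has a subharmonic extension $V$. Conjugating
$T_k$ by $\Pi$ interchanges the signs $\pm$, interchanges $\psi_k$ and $\chi_k$, and
replaces $\Gamma$ by $-\Gamma$. So we only treat the upper sign.

Fix $x_0\in I_+$, and rescale a small square about $x_0$ to $Q$ so that $\Gamma>0$ on
$Q_+$. We have $\Gamma_k\geq-C\tau_k$ on $Q_+$. By Harnack's inequality,
$\Gamma\geq cy$ for $\abs{x}\leq\frac34$ and $0<y\leq\frac18$. Choose $y_0\leq\frac18$
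with $128Cy_0\leq c$. Then \eqref{3.2} holds for $\Gamma_k$ with $\tau=C\tau_k$ and $k$
large. By \eqref{4.1} and Lemma~\ref{L3.2}, there is a disk $\Omega$ about $x_0$ such
that, on $\Omega\cap\bbC_+$ and for all large $k$,
\begin{equation} \label{4.2}
\abs{\psi_k(z)}\leq\exp(Cy^{-1/2}), \qquad \psi_k(z)\to0 .
\end{equation}

For numbers $\varphi,H$ with $\varphi H\neq1$, let
\[
P(\varphi,H)=\frac{1}{1-\varphi H}
\begin{pmatrix}-\varphi H&H\\-\varphi&1\end{pmatrix}.
\]
This is the projection onto $\binom{H}{1}$ along $\binom{1}{\varphi}$. For a constant
$w\in\ol\bbD$, put $P_k=T_kP(f_+,w)T_k^{-1}$. We have
\[
P(f_+,w)-P(f_+,f_-)=\frac{w-f_-}{(1-f_+w)D_f}\binom{1}{f_+}(-f_+,\ 1).
\]
Since $\det T_k=1$, $(-f_+,\,1)T_k^{-1}=\psi_k(-g_{k,+},\,1)$. Therefore
\begin{equation} \label{4.3}
\|P_k-P(g_{k,+},g_{k,-})\|\leq\frac{4\abs{\psi_k}^2}{\abs{1-f_+w}\,\abs{D_f}} .
\end{equation}

\smallskip
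(i) Let $w\in\bbD$. Then $P_k$ is analytic on $\bbC_+$, and $P_k=P(g_{k,+},H_k)$ away
from the poles of $H_k$. For $2\times2$ matrices $X$, define the convex Lipschitz
function
\[
N(X)=\abs{X_{12}-\ol{X_{21}}}+\Real(X_{11}-X_{22}).
\]
With $D=1-\varphi H$,
\begin{equation} \label{4.4}
N(P(\varphi,H))=\frac{\abs{H\bar D+\bar\varphi D}-(1-\abs{\varphi H}^2)}{\abs{D}^2} .
\end{equation}
Let $\abs{\varphi}\leq1$. If $\abs{H}\leq1$, then
\[
\abs{H\bar D+\bar\varphi D}
=\bigl|H(1-\abs{\varphi}^2)+\bar\varphi(1-\abs{H}^2)\bigr|
\leq(\abs{H}+\abs{\varphi})(1-\abs{\varphi H}),
\]
so \eqref{4.4} is at most $0$. If $\abs{H}\geq3$, we use
$1-\abs{\varphi H}^2\leq2\abs{D}$ to get
\begin{equation} \label{4.5}
N(P(\varphi,H))\geq\frac{\abs{H}-3}{\abs{D}}\geq\frac{\abs{H}-3}{\abs{H}+1} .
\end{equation}

Let $u_k=\max(N(P_k),0)$ on $\bbC_+$ and $u_k=0$ elsewhere. Since $\abs{H_k}<1$ on
$\bbR$, $u_k$ vanishes in a neighborhood of $\bbR$, which may depend on $k$. So $u_k$ is
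subharmonic on $\bbC$. As $N(P(g_{k,+},g_{k,-}))\leq0$, \eqref{4.2} and \eqref{4.3} show
that on $\Omega$ we have $u_k\leq\exp(C\abs{y}^{-1/2})$ and $u_k\to0$ pointwise. By
Lemma~\ref{L3.1}, the $u_k$ are locally uniformly bounded on $\Omega$. By the submean
inequality, $u_k\to0$ uniformly on the concentric disk $\Omega'$ of half the radius.

Once $u_k\leq\frac12$ there, \eqref{4.5} shows that $H_k$ has no poles in
$\Omega'\cap\bbC_+$ and is bounded by $7$. By \eqref{4.3}, $P_k\to P(g_+,g_-)$, so
$H_k=(P_k)_{12}/(P_k)_{22}\to g_-$. Proposition~\ref{P2.1} now gives (i).

\smallskip
(ii) Suppose $x_0$ is regular for $f_+$. This time take $\abs{w}=1$ with
$f_+(x_0)w\neq1$. Shrink $\Omega$ so that $f_+$ is analytic on its closure, unimodular
on its real points, and $f_+$ and $1-f_+w$ are bounded away from zero. Then $P_k$ is
analytic on all of $\Omega$. At real points it has the form $P(\varphi,H)$ with
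$\abs{\varphi}=\abs{H}=1$, and such matrices obey
\begin{equation} \label{4.6}
P_{12}=\ol{P_{21}}, \qquad P_{11}=\ol{P_{22}} .
\end{equation}
By reflection, $\|P_k(\bar z)\|=\|P_k(z)\|$. By \eqref{2.1}, \eqref{4.2}, and
\eqref{4.3}, $\|P_k\|\leq\exp(C\abs{y}^{-1/2})$. By Lemma~\ref{L3.1}, the $P_k$ form a
normal family on $\Omega$.

Hence $P=P(g_+,g_-)$ continues analytically to $\Omega$ and obeys \eqref{4.6} at real
points. Its trace is one, so $\Real P_{22}=\frac12$ there. Thus $g_-=P_{12}/P_{22}$ and
$g_+=-P_{21}/P_{22}$ are analytic near $x_0$, and $D_g=1/P_{22}\neq0$. On the real axis,
$\abs{g_+}=\abs{g_-}$ and $\abs{g_+g_-}=\abs{P_{11}/P_{22}}=1$. So $x_0\notin\spec(g)$.

\smallskip
(iii) On the same disk, the functions $\tau_k^{-1}\log\|T_k\binom{1}{f_+}\|$ are
subharmonic and uniformly bounded. They tend to $-\Gamma$ for $y>0$. By \eqref{2.2} and
$f_+(\bar z)=1/\ol{f_+(z)}$, they also do so for $y<0$. So $\Delta\Gamma\leq0$ on
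$\Omega$ as a distribution. But $\Gamma=V$ a.e.\ on $\Omega$, so $\Delta\Gamma\geq0$ as
well.

\smallskip
(iv) $T_k(x)$ preserves the form $\abs{u_1}^2-\abs{u_2}^2$, so
$\abs{\psi_k}^2(1-\abs{g_{k,+}}^2)=1-\abs{f_+}^2$ a.e.\ on $\bbR$. Thus
$\Gamma_k\leq-\frac12\log(1-\abs{f_+}^2)$ on $\Sigma(f_+)$. Divide by $\tau_k$ and take
the weak-$*$ limit.
\end{proof}

\section{Asymptotics of Toda and KdV Flows} \label{s5}

Let $p$ be a real polynomial of degree $d\geq1$. The corresponding flow of the Toda
hierarchy is
\begin{equation} \label{5.1}
\dot J=[B,J], \qquad B=p(J)_>-p(J)_< ,
\end{equation}
where the subscripts denote the strictly upper and lower triangular parts. The choice
$p(z)=z$ gives \eqref{1.1}. We recall the standard facts; see \cite[Ch.~12]{Tes} and
\cite{Rem19}. For bounded data, \eqref{5.1} has a unique global bounded solution. It
has $a_n(t)>0$, and $J(t)$ is unitarily equivalent to $J(0)$. The equation $Ju=zu$ is
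equivalent to $U_{n+1}=A_nU_n$, where
\[
U_n=\binom{u_n}{a_{n-1}u_{n-1}}, \qquad
A_n=\frac{1}{a_n}\begin{pmatrix}z-b_n&-1\\a_n^2&0\end{pmatrix}.
\]
For such $u$, the equation $\dot u=Bu$ takes the form $\dot U_n=W_nU_n$. Here $W_n$ is
traceless, its entries are real polynomials in $z$ and in finitely many $a_{n+j}$ and
$b_{n+j}$, and
\begin{equation} \label{5.2}
\dot A_n=W_{n+1}A_n-A_nW_n .
\end{equation}
For \eqref{1.1},
$W_n=\left(\begin{smallmatrix}z-b_n&-2\\2a_{n-1}^2&b_n-z\end{smallmatrix}\right)$.

\begin{proof}[Proof of Theorem~\ref{T1.1}]
{\it The transfer matrices.} Let $\dot Y_n=W_nY_n$ with $Y_n(0)=1$. By \eqref{5.2},
$U_n(0)\mapsto Y_n(t)U_n(0)$ maps solutions of $J(0)u=zu$ to solutions of $J(t)u=zu$.
Since $Y_n(t)^{\pm1}$ is bounded uniformly in $n$, this map preserves boundedness at
$+\infty$ and at $-\infty$. For $z\notin\spec(J)$, it therefore takes the Weyl solutions
$u^\pm$ to Weyl solutions. The vector $U_n^\pm$ is a multiple of $\binom{1}{M_\pm}$,
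with $M_\pm$ given by \eqref{1.4} for the matrix shifted by $n$.

Let $T_k$ be the matrix that takes $U_0(0)$ to $U_{n_k}(t_k)$, written in the
coordinates $(U^{(2)}+iU^{(1)},\,U^{(2)}-iU^{(1)})$. This change of coordinates turns
$SL(2,\bbR)$ into $SU(1,1)$. So $T_k$ is a transfer matrix, and it carries the pair
\begin{equation} \label{5.3}
f_+=\frac{M_+-i}{M_++i}, \qquad f_-=\frac{M_-+i}{M_--i}
\end{equation}
of $J(0)$ to the pair $g_k$ of $J(t_k)$ shifted by $n_k$. By strong convergence, $g_k$
tends to the pair $g$ of $\ti J$. This is a pair because $\abs{g_+}<1$ on $\bbC_+$.

We have $E(f_\pm)=E_\pm$ and $\Sigma(f_\pm)=\Sigma_\pm$, and the two meanings of
``reflectionless'' agree. Near a point outside $\spec(g)$, the functions
$1/(M_+-M_-)$ and $M_+M_-/(M_+-M_-)$ of $\ti J$ are analytic, and real on $\bbR$. They
are the expectations of $(z-\ti J)^{-1}$ in $\delta_0$ and $\ti a_{-1}\delta_{-1}$.
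These two vectors generate the block $\ti J^\circ$, so
$\spec(\ti J^\circ)\subset\spec(g)$.

\smallskip
{\it The growth rate.} Let $L_k\geq0$ be the sum of $\log(\|J\|/a_j(0))$ over the
$\abs{n_k}$ bonds between $0$ and $n_k$, and let $\tau_k=t_k+\abs{n_k}+L_k$. Moving
first in space and then in time, we see that $\log\|T_k\|=O(\tau_k)$ on compact sets.
Pass to a subsequence along which $n_k$ has a fixed sign and
\[
t_k/\tau_k\to\hat t, \qquad n_k/\tau_k\to\hat n, \qquad \Gamma_k/\tau_k\to\Gamma .
\]
For large $\abs{z}$, $u_{j+1}^+/u_j^+=a_jz^{-1}(1+O(z^{-1}))$, uniformly in $j$ and $t$.
Since $p(J)u^+=p(z)u^+$,
\[
\frac{\dot u_n^+}{u_n^+}=-p(z)+p(J)_{nn}+\frac{2(p(J)_>u^+)_n}{u_n^+}=-p(z)+O(1).
\]
So, uniformly for large $\abs{z}$,
\[
-\log\biggl|\frac{u_{n_k}^+(t_k)}{u_0^+(0)}\biggr|
=t_k\Real p(z)+n_k\log\abs{z}\pm L_k+O(t_k+\abs{n_k}),
\]
where the sign is that of $n_k$. The left side differs from $\Gamma_k$ by $O(1)$. Hence
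\begin{equation} \label{5.4}
\Gamma(z)=\hat t\Real p(z)+\hat n\log\abs{z}+h(z)
\end{equation}
with $h$ bounded and harmonic in a full neighborhood of infinity. If $\hat t=\hat n=0$,
then $\Gamma\equiv\pm1$. In all cases $\Gamma\not\equiv0$, and Theorem~\ref{T4.1} gives
(i) and (ii) with the sets \eqref{3.7}.

\smallskip
{\it The exceptional points.} For $x\in I_+\cup I_-$, let $U(x)$ be the component of
$\{\Gamma\neq0\}\cap\bbC_+$ adjacent to $x$. We claim that
\begin{equation} \label{5.5}
U(x)=U(x') \quad\Longrightarrow\quad [x,x']\subset I_+\cup I_- .
\end{equation}
Join $x$ to $x'$ by a simple arc in $U(x)$. With $[x,x']$, it bounds a Jordan domain. By
Proposition~\ref{P3.3}(ii), $\Gamma$ cannot take the opposite sign in this domain. By
the minimum principle it has no zeros there, and \eqref{5.5} follows.

Suppose there are $N$ real points outside $I_+\cup I_-$. By Proposition~\ref{P3.3}(i),
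we can interlace them with points $x_0<\dots<x_N$ of $I_+\cup I_-$. By \eqref{5.4},
$\Gamma$ has $d$ zeros on a large upper semicircle if $\hat t>0$, and none if
$\hat t=0$. Join each $x_j$ to this semicircle by a simple arc in $U(x_j)$ that stays in
the half-disk. By \eqref{5.5}, consecutive arcs lie in different components. So they are
disjoint, their endpoints lie on the semicircle in the same order as the $x_j$, and
$\Gamma$ has a zero between consecutive endpoints. Thus $N\leq d$, and $N=0$ if
$\hat t=0$.

Finally, let $p(z)=z$. If $\hat t=0$, one of $I_\pm$ is $\bbR$, and $\lambda$ is
infinite. If $\hat t>0$, \eqref{5.4} shows that $\pm x\in I_\pm$ for large $x>0$. So
there is exactly one exceptional point $\lambda$, and $I_\pm$ are as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1.3}]
The lattice cases follow from Theorems~\ref{T1.1} and \ref{T1.2}. The KdV equation is
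the compatibility condition for
\[
U_x=\begin{pmatrix}0&1\\q-z&0\end{pmatrix}U, \qquad
U_t=\begin{pmatrix}-q_x&2q+4z\\(2q+4z)(q-z)-q_{xx}&q_x\end{pmatrix}U,
\]
where $U=\binom{u}{u_x}$. Both matrices are traceless, real for real $z$, and bounded in
$(x,t)$. As above, we get transfer matrices $T_k$ that carry the pairs \eqref{5.3}, now
with $M_\pm=u_x^\pm/u^\pm$. They obey $\log\|T_k\|=O(\tau_k)$ with
$\tau_k=t_k+\abs{x_k}$. The $m$-functions converge when uniformly bounded potentials
converge locally uniformly.

Write $z=-\kappa^2$ with $\Real\kappa>0$, and let $z\to\infty$ along the positive
imaginary axis. Then $M_+=-\kappa+O(\kappa^{-1})$, and so
$u_t^+/u^+=4\kappa^3+O(\kappa)$, uniformly in $(x,t)$. Along a subsequence with
$(t_k,x_k)/\tau_k\to(\hat t,\hat x)\neq(0,0)$, we get
\[
\Gamma=\hat x\bigl(\Real\kappa+O(\abs{\kappa}^{-1})\bigr)
-\hat t\bigl(4\Real\kappa^3+O(\abs{\kappa})\bigr)\not\equiv0 .
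\]
Theorem~\ref{T4.1}(i) applies, and $I_+\cup I_-$ has full measure.
\end{proof}

\section{Asymptotics of Schur Flows} \label{s6}

In this section and in Section~\ref{s8}, $z$ is the variable in $\bbD\setminus\{0\}$. We
apply the earlier results through $z=e^{i\kappa}$, $\kappa\in\bbC_+$. The even extension
of $\Gamma$ is then $\Gamma(1/\bar z)=\Gamma(z)$. Put $\rho_n=(1-\abs{\alpha_n}^2)^{1/2}$,
$\omega_n=\frac12(z-z^{-1})-i\Ima(\bar\alpha_n\alpha_{n-1})$, and
\begin{equation} \label{6.1}
\begin{gathered}
A_n=\frac{z^{-1/2}}{\rho_n}\begin{pmatrix}z&-\bar\alpha_n\\-\alpha_nz&1\end{pmatrix},\\
W_n=\begin{pmatrix}\omega_n&-\bar\alpha_n-z^{-1}\bar\alpha_{n-1}\\
-\alpha_n-z\alpha_{n-1}&-\omega_n\end{pmatrix}.
\end{gathered}
\end{equation}
These are entire in $\kappa$. For real $\kappa$, they lie in $SU(1,1)$ and in its Lie
algebra. Multiplying out, one checks that \eqref{1.2} implies \eqref{5.2}. This is the
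zero curvature form of the Ablowitz--Ladik equation.

\begin{proof}[Proof of Theorem~\ref{T1.2}]
Let $f_{n,\pm}$ be the pair of the sequence shifted by $n$. The Schur algorithm says
that $A_n$ carries $f_n$ to $f_{n+1}$, and the factor $\chi$ in \eqref{2.3} is
\begin{equation} \label{6.2}
z^{-1/2}\rho_n^{-1}(1-\alpha_nzf_{n,-}).
\end{equation}
So $U_{n+1}=A_nU_n$ has solutions $U_n^+$ and $U_n^-$ that are multiples of
$\binom{1}{f_{n,+}}$ and $\binom{f_{n,-}}{1}$. The form
$R(U)=\abs{U^{(2)}}^2-\abs{z}^2\abs{U^{(1)}}^2$ obeys $R(A_nU)\geq\abs{z}^{-1}R(U)$, and
$R(U_n^-)$ is comparable to $\|U_n^-\|^2$. Hence $U_n^-$ grows exponentially at
$+\infty$ and decays at $-\infty$. The determinant of $U_n^+$ and $U_n^-$ is constant,
and $\abs{D_{f_n}}\geq1-\abs{z}$, so $U_n^+$ does the opposite. As in Section~\ref{s5},
the evolution $\dot U_n=W_nU_n$ preserves both families. On the half-line,
$f_{0,-}\equiv1$, and we use instead that $\binom11$ is an eigenvector of $W_0$ when
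$\alpha_{-1}=-1$.

Thus the matrix $T_k$ taking $U_0(0)$ to $U_{n_k}(t_k)$ carries the initial pair to that
of $\alpha(t_k)$ shifted by $n_k$. Schur functions depend continuously on their
parameters in $\ol\bbD$, so these pairs converge to the pair of $\ti\alpha$.

Let $L_k$ be the sum of $\log(1/\rho_j(0))$ over the $\abs{n_k}$ steps between $0$ and
$n_k$. Let $\tau_k=t_k+\abs{n_k}+L_k$, and define $\hat t,\hat n,\Gamma$ along a
subsequence as before. For $0<\abs{z}\leq\frac12$, we have
$\Gamma_k=\log\abs{\chi_k}+O(1)$, and the logarithmic time derivative of the second
component of $U_n^-$ is $1/(2z)+O(1)$. With \eqref{6.2}, this gives
\begin{equation} \label{6.3}
\Gamma(z)=\tfrac12\hat t\Real z^{-1}-\tfrac12\hat n\log\abs{z}+h(z)
\end{equation}
with $h$ harmonic in $\bbD$. If $\hat t=\hat n=0$, then $\Gamma\equiv\pm1$, with the
sign of $n_k$. So Theorem~\ref{T4.1} applies and gives (i) and (ii).

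It remains to show that $I_\pm$ are arcs. The proof of Proposition~\ref{P3.3}(ii) shows
that every component of $\{\Gamma\neq0\}$ in $\bbD\setminus\{0\}$ accumulates at $0$. By
\eqref{6.3}, $\{\Gamma>0\}$ meets each small circle about $0$ in a connected set. Hence
$\{\Gamma>0\}$ is connected or empty. Join two points of $I_+$ by a simple arc in this
set. The arc cuts $\bbD$ into two parts, and $\Gamma>0$ in the part that does not
contain $0$. So one of the two arcs of $\partial\bbD$ between the points lies in $I_+$.
Thus $I_+$ is connected, and so is $I_-$. Their union has full measure, so it omits at
most two points.
\end{proof}

\section{Finite Gap Backgrounds and Solitons} \label{s7}

If $\ti J$ is reflectionless on a set of positive measure, then $\ti a_{-1}\neq0$.
Otherwise $M_-\equiv0$, and $M_+$ would vanish on a set of positive measure. Under the
hypotheses of Theorem~\ref{T1.4}, this applies to all limit points with $t_k=0$, since
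for them $\lambda$ is infinite. So $\inf_na_n(0)>0$ and $L_k=O(\abs{n_k})$. In
particular, $(\hat t,\hat n)\neq(0,0)$.

\begin{proof}[Proof of Theorem~\ref{T1.4}]
Here $\hat t>0$, and we divide $\Gamma$ by $\hat t$. Let $\fre$ be the closure of
$(E_+\cap I_+)\cup(E_-\cap I_-)$. By Theorem~\ref{T1.1}, $\ti J$ is reflectionless on
$\fre$ and $\spec(\ti J^\circ)\subset\fre\cup\{\lambda\}$. The reflectionless property
also gives $\fre\subset\spec(\ti J^\circ)$. We must show that $\fre$ is determined by
$q$ and $E_\pm$.

By Theorem~\ref{T4.1}(iii), the locally bounded function $\Gamma$ is harmonic off
$\fre\cup\{\lambda\}$, and hence off $\fre$. By Theorem~\ref{T4.1}(iv) and \eqref{3.7},
its boundary values vanish a.e.\ on $\fre$. So $\Gamma$ solves a Dirichlet problem in
the complement of finitely many intervals. It is therefore continuous on $\bbC$, and its
normal derivative on $\fre$ has at worst inverse square root singularities. By
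\eqref{5.4},
\[
\Gamma(z)=\Real z+\int\log\abs{z-x}\,d\nu(x)+c, \qquad \nu(\bbR)=q,
\]
where $\nu$ is a signed measure of finite energy. By Hopf's lemma, $\supp\nu=\fre$, the
positive part of $\nu$ lives on $E_+\cap I_+$, and the negative part lives on
$E_-\cap I_-$. By Theorem~\ref{T4.1}(iv), $\pm\Gamma\leq0$ on all of $E_\pm$.

Let $(\Gamma_1,\nu_1)$ and $(\Gamma_2,\nu_2)$ both have these properties for the same
$q$ and $E_\pm$. Then
\[
\int(\Gamma_1-\Gamma_2)\,d(\nu_1-\nu_2)=-\int\Gamma_1\,d\nu_2-\int\Gamma_2\,d\nu_1\geq0 .
\]
The left side equals $\iint\log\abs{x-x'}\,d(\nu_1-\nu_2)(x)\,d(\nu_1-\nu_2)(x')$. Since
$\nu_1-\nu_2$ has total mass zero, this is negative unless $\nu_1=\nu_2$
\cite[Lemma~I.1.8]{ST}. So $\fre=\fre(q)$ is determined.

If $\fre(q)\neq\emptyset$, apply the result to $n_k+j$ for each $j$. By the first
paragraph of this section, no $\ti a_j$ vanishes.
\end{proof}

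\begin{proof}[Proof of Theorem~\ref{T1.5}]
By Theorem~\ref{T1.1}, every limit point is reflectionless on $[-2,2]$, so it is a
single block. Its spectrum consists of $[-2,2]$ and at most the one further point
$\lambda$. By strong convergence, such a point is one of the $\lambda_j$. The only
Jacobi matrix with spectrum $[-2,2]$ that is reflectionless there is the free one
\cite[Ch.~8]{Tes}. So we must decide when $\lambda_j\in\spec(\ti J)$.

The eigenvalue $\lambda_j$ of $J(t)$ is simple and isolated. Let $u$ be its normalized
eigenvector. The Combes--Thomas estimate for the Riesz projection gives
$\abs{u_nu_m}\leq Ce^{-c\abs{n-m}}$, uniformly in $t$. Hence, for every $L$,
\[
1=\sum_{n,m}\abs{u_nu_m}^2\leq(2L+1)\max_n\abs{u_n}^2+C'e^{-cL}.
\]
So $\abs{u_{N_j(t)}}\geq c'>0$ and $\abs{u_n}\leq C''e^{-c\abs{n-N_j(t)}}$. The
projection onto $u$ is a fixed continuous function of $J(t)$. Its shifts therefore
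converge strongly to the spectral projection of $\ti J$ at $\lambda_j$. This limit is
nonzero if $n_k-N_j(t_k)$ is bounded, and zero if $\abs{n_k-N_j(t_k)}\to\infty$.

To prove \eqref{1.5}, take $t_k\to\infty$ and $n_k=N_j(t_k)$, and pass to a subsequence.
Then $\lambda=\lambda_j$. As in the previous proof, $\Gamma$ is harmonic off $[-2,2]$
and vanishes on it. Writing $z=\zeta+\zeta^{-1}$ with $\abs{\zeta}>1$, we get from
\eqref{5.4}
\[
\Gamma=\hat t\Real(\zeta-\zeta^{-1})+\hat n\log\abs{\zeta} .
\]
Since $\lambda_j\notin I_+\cup I_-$, $\Gamma(\lambda_j)=0$. So $\hat t\neq0$, and
$\hat n/\hat t$ is the right side of \eqref{1.5}.
\end{proof}

\section{Uniform Asymptotics for Schur Flows} \label{s8}

We will use the equilibrium measure found by Gross--Witten \cite{GW}; see also
\cite[Sec.~4]{BDJ}. For $\gamma\geq0$, there is a unique probability measure $\nu$ of
finite energy on $\partial\bbD$ for which
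$2\int\log\abs{z-w}\,d\nu(w)+\gamma\Real z$ equals a constant $\nu$-a.e.\ and is at most
that constant quasi-everywhere on $\partial\bbD$. Its support is $\partial\bbD$ if
$\gamma\leq1$. If $\gamma>1$, its support is
\begin{equation} \label{8.1}
\{e^{i\theta}\mid\abs{\theta}\leq\theta_c\}, \qquad \sin^2(\theta_c/2)=1/\gamma .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T1.6}]
By compactness, it suffices to examine $\ti\alpha_0$ and $\ti\alpha_{-1}$ for limit
points with $t_k\to\infty$. Let $g$ be the pair of $\ti\alpha$, so that
\[
g_+(0)=0, \qquad g_+'(0)=\ti\alpha_0, \qquad g_-(0)=-\ol{\ti\alpha_{-1}} .
\]
If $g_+=\bar g_-$ a.e.\ on $\partial\bbD$, then both functions are constant, hence zero.
This proves (a).

In (b), $\Sigma_+=\partial\bbD$ and $E_-=\emptyset$. By Theorem~\ref{T4.1}(iii) and
(iv), $\Gamma$ vanishes on $I_+$, and it is harmonic across $I_-$ and negative there. In
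particular $\Gamma\not\equiv1$, so $(\hat t,\hat n)\neq(0,0)$. The even extension of
$\Gamma$ is subharmonic off the exceptional points and bounded near them. So it is
subharmonic on $\bbC\setminus\{0\}$. Its Riesz measure $\nu$ has no atoms and has
support $\ol{I_+}$. By \eqref{6.3} and Liouville's theorem, $\nu$ has mass $\hat n$ and
\begin{equation} \label{8.2}
\Gamma(z)=\int\log\abs{z-w}\,d\nu(w)-\tfrac12\hat n\log\abs{z}
+\tfrac12\hat t\Real(z+z^{-1})+c .
\end{equation}
If $\hat n>0$, then $\nu/\hat n$ is the equilibrium measure above, with
$\gamma=2\hat t/\hat n$. Put $F=(1+g_+g_-)/D_g$. Then $\Real F>0$, $F(0)=1$, and
\begin{equation} \label{8.3}
F'(0)=-2\ti\alpha_0\ol{\ti\alpha_{-1}} .
\end{equation}
There are three cases.

\smallskip
{\it Case $\hat n\geq2\hat t$.} Then $I_+$ has full measure, and
$\ti\alpha_0=\ti\alpha_{-1}=0$ as in (a).

\smallskip
{\it Case $\hat n=0$.} By \eqref{8.2}, $\Gamma=\hat t\cos\theta+c$ on the circle, and
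this is at most $0$. So $I_-\supset\partial\bbD\setminus\{1\}$ and
$\spec(g)\subset\{1\}$. Hence $F=(1+z)/(1-z)$. By \eqref{8.3}, $\abs{\ti\alpha_0}=1$ and
$\ti\alpha_{-1}=-\ti\alpha_0$.

\smallskip
{\it Case $0<\hat n<2\hat t$.} Then $I_+$ is the interior of the arc \eqref{8.1}. The
pair $g$ is reflectionless on $I_+$ and has no spectrum in $I_-$. For $\abs{\zeta}=1$,
put
\[
G_\zeta=\frac{(1-\zeta g_-)(1-\bar\zeta g_+)}{D_g}
=F-\zeta\frac{g_-}{D_g}-\bar\zeta\frac{g_+}{D_g} .
\]
Its real part is positive in $\bbD$, because
\[
\frac{2}{G_\zeta}=\frac{1+\zeta g_-}{1-\zeta g_-}+\frac{1+\bar\zeta g_+}{1-\bar\zeta g_+} .
\]
It is positive a.e.\ on $I_+$. On $I_-$ it is analytic and purely imaginary, so its
imaginary part decreases in $\theta$. Thus its argument on $I_-$ is $\pi/2$ up to some
point $w\in\ol{I_-}$ and $-\pi/2$ after it. A function with positive real part is
determined, up to a constant factor, by its boundary argument. So $G_\zeta$ is a
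constant multiple of $(z-w)/S(z)$, where
\[
S(z)=(1-2z\cos\theta_c+z^2)^{1/2}, \qquad S(0)=1 .
\]
Taking $\zeta=1,-1,i$, we see that
\[
h_0=SF, \qquad h_-=\frac{Sg_-}{D_g}, \qquad h_+=\frac{Sg_+}{zD_g}
\]
are bounded analytic functions on $\bbD$. We have $\bar S=\pm S/z$ on $I_\pm$. Since
$g_+=\bar g_-$ on $I_+$ and $\abs{g_\pm}=1$ on $I_-$, it follows that
$\bar h_0=h_0/z$ and $\bar h_-=h_+$ a.e.\ on $\partial\bbD$. Hence $h_0=1+z$, and
$h_\pm$ are conjugate constants. Evaluating $h_\pm$ at $0$ gives
$\ti\alpha_{-1}=-\ti\alpha_0$. Then \eqref{8.3} and $F=(1+z)/S$ give
\[
\abs{\ti\alpha_0}^2=\frac{1+\cos\theta_c}{2}=1-\frac{\hat n}{2\hat t} .
\]

This proves \eqref{1.6}. For real data and $\varepsilon>0$, \eqref{1.6} shows that the
signs of $\alpha_n(t)$ alternate for $-1\leq n\leq(2-\varepsilon)t$ once $t$ is large.
Since $\alpha_{-1}=-1$, the last assertion follows.
\end{proof}

\section*{Appendix: Levinson's Theorem}

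We prove Lemma~\ref{L3.1} by the argument of Domar \cite{Dom}. For $L>2$, let
$w(L)=(C/\log(L/2))^2$, so that $v\leq L/2$ where $\abs{y}\geq w(L)$. Suppose
$v(z)\geq L$ and that the closed disk of radius $8w(L)$ about $z$ lies in $\Omega$. The
strip $\abs{y}<w(L)$ covers less than a quarter of this disk. By the submean inequality,
the disk contains a point where $v\geq2L$.

Iterating, we get points $z_j$ with $v(z_j)\geq2^jL$, all within distance
$8\sum_{j\geq0}w(2^jL)$ of $z$. This sum tends to zero as $L\to\infty$. Given a compact
subset of $\Omega$, choose $L$ so that the sum is less than both $1$ and half the
distance from the subset to $\partial\Omega$. If $v\geq L$ at a point of the subset,
then $v$ is unbounded above on a larger compact subset of $\Omega$. This contradicts
upper semicontinuity. \qed

\begin{thebibliography}{99}

\bibitem{ACS} I.~Athanasopoulos, L.~A.~Caffarelli, and S.~Salsa, {\it The structure of
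the free boundary for lower dimensional obstacle problems}, Amer. J. Math. {\bf 130}
(2008), 485--498.

\bibitem{BDJ} J.~Baik, P.~Deift, and K.~Johansson, {\it On the distribution of the
length of the longest increasing subsequence of random permutations}, J. Amer. Math.
Soc. {\bf 12} (1999), 1119--1178.

\bibitem{BCL} D.~Barrios Rolan\'{\i}a, B.~de la Calle Ysern, and G.~L\'opez Lagomasino,
{\it Ratio and relative asymptotics of polynomials orthogonal with respect to varying
Denisov-type measures}, J. Approx. Theory {\bf 139} (2006), 223--256.

\bibitem{BP} S.~V.~Breimesser and D.~B.~Pearson, {\it Asymptotic value distribution for
solutions of the Schr\"odinger equation}, Math. Phys. Anal. Geom. {\bf 3} (2000),
385--403.

\bibitem{BRZ} J.~Breuer, E.~Ryckman, and M.~Zinchenko, {\it Right limits and
reflectionless measures for CMV matrices}, Comm. Math. Phys. {\bf 292} (2009), 1--28.

\bibitem{CFH} M.~Chen, E.~Fan, and J.~He, {\it Long-time asymptotic analysis for
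defocusing Ablowitz--Ladik system with initial value in lower regularity},
arXiv:2207.07387.

\bibitem{CS} W.~Craig and B.~Simon, {\it Subharmonicity of the Lyaponov index}, Duke
Math. J. {\bf 50} (1983), 551--560.

\bibitem{DKKZ} P.~Deift, S.~Kamvissis, T.~Kriecherbauer, and X.~Zhou, {\it The Toda
rarefaction problem}, Comm. Pure Appl. Math. {\bf 49} (1996), 35--83.

\bibitem{DLT} P.~Deift, L.~C.~Li, and C.~Tomei, {\it Toda flows with infinitely many
variables}, J. Funct. Anal. {\bf 64} (1985), 358--402.

\bibitem{Dom} Y.~Domar, {\it On the existence of a largest subharmonic minorant of a
given function}, Ark. Mat. {\bf 3} (1957), 429--440.

\bibitem{EMT} I.~Egorova, J.~Michor, and G.~Teschl, {\it Long-time asymptotics for the
Toda shock problem: non-overlapping spectra}, Zh. Mat. Fiz. Anal. Geom. {\bf 14} (2018),
406--451.

\bibitem{GZ} F.~Gesztesy and M.~Zinchenko, {\it Weyl--Titchmarsh theory for CMV
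operators associated with orthogonal polynomials on the unit circle}, J. Approx. Theory
{\bf 139} (2006), 172--213.

\bibitem{Gol} L.~Golinskii, {\it Schur flows and orthogonal polynomials on the unit
circle}, Sb. Math. {\bf 197} (2006), 1145--1165.

\bibitem{GW} D.~J.~Gross and E.~Witten, {\it Possible third-order phase transition in
the large-$N$ lattice gauge theory}, Phys. Rev. D {\bf 21} (1980), 446--453.

\bibitem{Kam} S.~Kamvissis, {\it On the long time behavior of the doubly infinite Toda
lattice under initial data decaying at infinity}, Comm. Math. Phys. {\bf 153} (1993),
479--519.

\bibitem{KaT} S.~Kamvissis and G.~Teschl, {\it Long-time asymptotics of the periodic
Toda lattice under short-range perturbations}, J. Math. Phys. {\bf 53} (2012), 073706.

\bibitem{KS} R.~Killip and B.~Simon, {\it Sum rules for Jacobi matrices and their
applications to spectral theory}, Ann. of Math. {\bf 158} (2003), 253--321.

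\bibitem{Kot} S.~Kotani, {\it On limit set of KdV flow: An extension of Remling
theorem}, arXiv:1304.6785.

\bibitem{KrT} H.~Kr\"uger and G.~Teschl, {\it Long-time asymptotics of the Toda lattice
for decaying initial data revisited}, Rev. Math. Phys. {\bf 21} (2009), 61--109.

\bibitem{Mo} J.~Moser, {\it Finitely many mass points on the line under the influence of
an exponential potential---an integrable system}, Lecture Notes in Phys. {\bf 38},
Springer, 1975, 467--497.

\bibitem{Rem11} C.~Remling, {\it The absolutely continuous spectrum of Jacobi matrices},
Ann. of Math. {\bf 174} (2011), 125--171.

\bibitem{Rem15} C.~Remling, {\it Generalized reflection coefficients}, Comm. Math. Phys.
{\bf 337} (2015), 1011--1026.

\bibitem{Rem19} C.~Remling, {\it Toda maps, cocycles, and canonical systems}, J. Spectr.
Theory {\bf 9} (2019), 1327--1365.

\bibitem{ST} E.~B.~Saff and V.~Totik, {\it Logarithmic Potentials with External Fields},
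Springer, 1997.

\bibitem{OPUC} B.~Simon, {\it Orthogonal Polynomials on the Unit Circle, Parts 1 and 2},
Amer. Math. Soc., 2005.

\bibitem{Sim07} B.~Simon, {\it Zeros of OPUC and long time asymptotics of Schur and
related flows}, Inverse Probl. Imaging {\bf 1} (2007), 189--215.

\bibitem{Tes} G.~Teschl, {\it Jacobi Operators and Completely Integrable Nonlinear
Lattices}, Amer. Math. Soc., 2000.

\bibitem{Tot} V.~Totik, {\it Weighted Approximation with Varying Weight}, Lecture Notes
in Math. {\bf 1569}, Springer, 1994.

\bibitem{VDO} S.~Venakides, P.~Deift, and R.~Oba, {\it The Toda shock problem}, Comm.
Pure Appl. Math. {\bf 44} (1991), 1171--1242.

\bibitem{Zyg} A.~Zygmund, {\it Trigonometric Series}, 2nd ed., Vol.~II, Cambridge Univ.
Press, 1959.

\end{thebibliography}

\end{document}
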